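\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\qed{\quad \vrule height7.5pt width4.17pt depth0pt}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cp}{\mathrm{Cap}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title{Hitting properties of a random string\\ in a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the random string in a $d$-dimensional Riemannian manifold and, more
generally, singular systems
\[
\partial_t u=\partial_x^2u+\Gamma(u)(\partial_xu,\partial_xu)+b(u)+\sigma(u)\xi
\]
driven by nondegenerate space-time white noise. A compact set is hit with
positive probability exactly when it has positive capacity of order $d-6$. We
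prove the corresponding criterion for a set to contain multiple points of any
prescribed type, and determine the dimensions in which each type occurs. All
critical dimensions are included.
\end{abstract}

\section{Introduction}\label{s1}

The subject of this paper is the system
\begin{equation}\label{spde}
\partial_t u=\partial_x^2u+\Gamma(u)(\partial_xu,\partial_xu)+b(u)+\sigma(u)\xi,
\qquad t>0,\ x\in\T=\R/\mathbf Z,
\end{equation}
where $u$ takes values in $\R^N$ and $\xi$ is an $\R^m$-valued space-time white
noise. The case $\Gamma=0$, $b=0$, $\sigma=I$ is Funaki's random string
\cite{Fu}, whose hitting properties were found by Mueller and Tribe \cite{MT}.
The quadratic term appears as soon as the string lives in a curved space, since
the elastic force then involves the Christoffel symbols. It also appears in
coupled KPZ equations. As $\partial_xu$ is only a distribution, this term has
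no classical meaning. The solutions, including the string in a manifold, are
constructed by renormalisation in Bruned, Gabriel, Hairer and Zambotti
\cite{BGHZ}.

Suppose that the string moves in a $d$-dimensional manifold and that the noise
acts in every tangent direction. Here are the main consequences of Theorems
\ref{hitting} and \ref{multiple}, which are stated in Sections \ref{s4} and
\ref{s5}. In the last three, $k\ge2$ and each alternative holds almost surely.
\begin{itemize}
\item A compact set is hit with positive probability if and only if its
capacity of order $d-6$ is positive. So points are hit if and only if $d\le5$.
\item At a fixed time the string has $k$-fold points if and only if
$(k-1)d<2k$.
\item There are times at which it has $k$-fold points if and only if
$(k-1)d<2k+4$.
\item Its range has $k$-fold points if and only if $(k-1)d<6k$.
\end{itemize}
More generally we consider points that are visited $k_1$ times at one instant,
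$k_2$ times at a later instant, and so on. We characterise by a capacity the
sets which can contain such points.

For the linear equation, the statement about points and the cases $k=2$ are the
results of \cite{MT}. Dalang, Khoshnevisan and Nualart \cite{DKN1} bounded
hitting probabilities for additive noise from below by capacity and from above
by Hausdorff measure, both of order $d-6$. Critical dimensions for wide classes
of Gaussian fields are treated in \cite{DMX1,DLMX,HLX}. For It\^o equations,
where $\Gamma=0$ and $\sigma$ is not constant, the two bounds were proved in
\cite{DKN2} with an arbitrarily small loss in the order. Dalang and Pu
\cite{DP} removed the loss from the lower bound. Dalang, Nualart and Pu
\cite{DNP} removed it from the upper bound when the coordinates are
independent. In dimension six, Dalang, Mueller and Xiao \cite{DMX2} showed that
almost every point is polar, and polarity of every point is asserted in the
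preprint \cite{LX}, which we do not use. These papers rest on Gaussian
structure, or on It\^o and Malliavin calculus with moment bounds. For singular
equations there are results on the existence of densities \cite{CFG,GL,Sch},
but we know of no published hitting theorem for (\ref{spde}) with general
$\Gamma$.

Our arguments use no moments of the solution. In Section \ref{s2} we describe,
for a fixed realisation of the noise, how the string responds when the noise is
shifted. In Section \ref{s3} we shift it by finitely many small bumps and
obtain upper and lower density bounds of the right order at all scales.
Sufficiency of positive capacity then follows from a second moment argument, as
in \cite{MT,DKN1}. For necessity we stop the string when it first meets the
set, as one does for Brownian motion. The difficulty is that the string may be
unusually rough at the point of contact. We show that it is unlikely to be
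rough at most of the scales which carry the potential of the set. This is done
in Section \ref{s4}. Section \ref{s5} contains the almost sure statements. We
do not treat recurrence, and all results concern the string up to its lifetime.

We now fix the hypotheses. The coefficients $\Gamma,b,\sigma$ are smooth, and
bounded together with each of their derivatives. Let $M\subseteq\R^N$ be a
connected $d$-dimensional smooth submanifold without boundary, closed as a
subset. Put $\alpha=1/8$. Let $\mathcal C$ be the closure of the smooth loops
in the $C^\alpha$ norm $\|\cdot\|$, and let $\mathcal C_M$ consist of its
$M$-valued elements. The solution of (\ref{spde}), recalled in Section
\ref{s2}, is a Markov process in $\mathcal C$ with a lifetime
$\zeta\in(0,\infty]$. We start it from $f\in\mathcal C_M$ and assume
throughout:
\begin{itemize}
\item[(H)] The range of $\sigma(y)$ is $T_yM$ for every $y\in M$, and solutions
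started in $\mathcal C_M$ almost surely stay there until time $\zeta$.
\end{itemize}
When $M=\R^d$, this says only that $\sigma$ has rank $d$, and $\Gamma$ is
arbitrary. It also holds for the geometric solutions of \cite{BGHZ} in a
compact Riemannian manifold embedded isometrically in $\R^N$. There $-\Gamma$
extends the second fundamental form and $\sigma(y)$ is the projection onto
$T_yM$.

For $z=(t,x)$ we write $|z|=|t|^{1/2}+|x|$. The heat semigroup is $P_t$, and
$(\F_t)$ is the completed filtration of the noise. For a tuple $\bz=(z_i)$ we
put $u(\bz)=(u(z_i))$, and tuples of vectors carry the maximum norm. Positive
constants $c,C$ may differ between occurrences.

\section{The flow of the string}\label{s2}

We realise $\xi$ on the space $\Omega$ of distributions
$(\partial_t-\partial_x^2)F$ with $F$ continuous on $\R\times\T$. Let $X$ be
the continuous solution of $\partial_tX=\partial_x^2X+\xi$ on $t>0$, with $X=0$
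for $t\le0$. Its normalised oscillation is
\[
O_\ell(z)=\ell^{-1/2}\sup\{|X(z')-X(z'')|:\ |z'-z|\le\ell,\ |z''-z|\le\ell\},
\]
and we set $O_\ell(\bz)=\max_iO_\ell(z_i)$.

\begin{lemma}\label{osc}
Each moment of $O_\ell(z)$ is bounded uniformly in $z$ and $\ell\le1$. There
are $c,C$ such that for every finite set $S$ of nonnegative integers,
\[
P\Big(\sum_{n\in S}O_{4^{-n}}(z)\ge\lambda|S|\Big)\le e^{-c\lambda^2|S|}
\qquad\text{for }\lambda\ge C.
\]
\end{lemma}

\noindent\textbf{Proof.} Since $E|X(z)-X(z')|^2\le C|z-z'|$, the first
assertion follows from Dudley's bound and Borell's inequality. The sum is a
supremum of Gaussian variables $\sum_{n\in S}2^n\Delta_n$, where $\Delta_n$ is
the component along a unit vector of an increment over a distance at most
$2\cdot4^{-n}$. By Borell's inequality it suffices to bound their variances by
$C|S|$. These variances only increase if the noise at negative times is
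included in the increments. Plancherel's theorem then bounds the covariance of
increments at scales $\ell'\le\ell$ by
\[
C\sum_{p\in2\pi\mathbf Z}\int
\frac{(1\wedge(\ell^2|\omega|+\ell|p|))\,(1\wedge(\ell'^2|\omega|+\ell'|p|))}
{\omega^2+p^4}\,d\omega\le C\ell'\Big(1+\log\frac{\ell}{\ell'}\Big).
\]
So the terms of index $n,n'$ have covariance at most
$C(1+|n-n'|)2^{-|n-n'|}$. \qed

\medskip

Fix a smooth compactly supported mollifier, even in $x$ and supported in $t>0$,
and let $\xi_\epsilon$ be the noise mollified at parabolic scale $\epsilon$.
The approximate equation is (\ref{spde}) with $\xi_\epsilon$ in place of $\xi$
and $b+b_\epsilon$ in place of $b$. The BPHZ counterterm $b_\epsilon$ is a
linear combination of finitely many vector fields, each obtained by contracting
derivatives of $\Gamma$ and $\sigma$ along a tree. The coefficients of the
combination depend only on $\epsilon$ and the mollifier. Write
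$\varphi^\epsilon_{s,t}$ for the flow of this equation. For every
$\xi\in\Omega$ we define
\[
u_t=\lim_{\epsilon\to0}\varphi^\epsilon_{0,t}(f)
\]
along a sequence chosen below, on the largest interval $[0,\zeta)$ on which the
convergence is locally uniform in $\mathcal C$. The other notions of solution
in \cite{BGHZ} differ from this one by a change of $b$, so they are covered too.

Differentiating once or twice in the initial condition gives systems of the
same form in $\R^{2N}$ and $\R^{4N}$, with smooth coefficients. Contraction
along a tree commutes with this operation, so these systems carry their own
BPHZ counterterms. For $R\ge1$ and $T\le1$, let $G'(R,T)$ be the set of $\xi$
such that, for each of the three systems, the following holds for all
$s\in[0,T]$ and all data $f$ at time $s$ with $\|f\|\le R$.
\begin{itemize}
\item[(i)] For $\epsilon$ below a threshold independent of $s$ and $f$, the
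solution $w^\epsilon$ exists on $[s,T]$, and $w^\epsilon_t-P_{t-s}f$ has
parabolic $C^\alpha$ norm at most $1$ on $[s,T]\times\T$.
\item[(ii)] $w^\epsilon$ converges in this norm to a limit $w$, uniformly in
$s$ and $f$.
\item[(iii)] If $z=(t,x)$, $z'=(t',x')$, $s<t'\le t\le T$ and
$|z-z'|\le\frac12\sqrt{t-s}$, then
\[
|w(z')-w(z)-\hat\sigma(w(z))(X(z')-X(z))|\le CR\,|z-z'|^{3/4}(t-s)^{-5/16}.
\]
Here $\hat\sigma$ is the noise coefficient of the system and $C$ is a
sufficiently large fixed constant.
\end{itemize}
This event decreases in $T$. Up to a null set it depends only on the noise in
$[0,T]$. The next proposition is all that we take from the theory of regularity
structures.

\begin{prop}\label{local}
There is a sequence $\epsilon\to0$ such that, almost surely, for all
$R,S<\infty$ there is $T>0$ with $\xi(s_0+\cdot)\in G'(R,T)$ for every
$s_0\in[0,S]$.
\end{prop}

\noindent\textbf{Proof.} This is the local solution theory of \cite{Ha}, with
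the models of \cite{BHZ,CH} and the identification of the renormalised equation
in \cite{BCCH}. See \cite{BGHZ} for the present system. We explain how
(i)--(iii) are read off.

The BPHZ models of $\xi_\epsilon$ converge in probability. Along a sequence
they converge almost surely on bounded time intervals, and we fix such a $\xi$.
The functions $w^\epsilon$ and $w$ are the reconstructions of fixed points
\[
W=Pf+\mathcal P(\mathbf 1_{t>s}F(W))
\]
in the weighted space $\mathcal D^{\gamma,\alpha}$, with $\gamma$ slightly
above $3/2$. The nonlinearity $F$ is locally Lipschitz from this space to
$\mathcal D^{\gamma',2\alpha-2}$ for some $\gamma'>0$ \cite[Section 6]{Ha}. As
$2\alpha-2>-2$, Theorem 7.1 of \cite{Ha} shows that $W-Pf$ has norm
$O(T^{\alpha/2})$. The constant depends only on $R$, the coefficients and the
norm of the model. The fixed point is locally Lipschitz in the model, uniformly
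over bounded data, by the contraction argument of \cite[Theorem 7.8]{Ha}.

Now $W$ is $w\mathbf 1+\hat\sigma(w)\mathcal I\Xi$ plus symbols of degree
greater than $3/4$. The defining bounds of $\mathcal D^{\gamma,\alpha}$,
applied to the coefficient of $\mathbf 1$, give (i) and (ii). Since
$(\alpha-3/4)/2=-5/16$, they also give (iii) for the increments of $w-Pf$, with
a constant that tends to zero with $T$, and with $X$ replaced by the
convolution of $\xi$ with a truncated heat kernel. That convolution differs
from $X$ by a smooth function and the heat flow of a $C^{1/4}$ function,
uniformly in $s_0$. As $1/4>\alpha$, the difference also contributes a constant
that tends to zero with $T$. The term $Pf$ contributes $C\|f\|$. \qed

\medskip

In particular $\zeta$ is almost surely the blow-up time of $\|u_t\|$. On
$G'(R,T)$ the flows converge, with their first two derivatives, to a flow
$\varphi_{s,t}$ on the ball of radius $R$. By (i),
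\[
\|\varphi_{s,t}(f)\|\le\|f\|+1,\qquad\|D\varphi_{s,t}(f)\|\le2,\qquad
\|D^2\varphi_{s,t}(f)\|\le1.
\]
Put $\Phi_{s,t}(f)\eta=D\varphi_{s,t}(f)[\sigma(f)\eta]$. Then
$\|\Phi_{s,t}(f)\|\le C_0(1+\|f\|)$, where $C_0$ depends only on $\sigma$. We
define
\[
R_1=(R+2)e^{C_0R},\qquad G=G(R,T)=G'(R_1,T).
\]
Thus $P(G(R,T))\to1$ as $T\to0$.

A \emph{shift} is a bounded measurable map $h$ from $[0,T]$ to the
$\R^m$-valued loops in $\mathcal C$, extended by zero. Put
$\|h\|_1=\int\|h_s\|ds$ and
\[
[h]=\sup_{t\le T}\int_0^t\Big((t-s)^{-3/16}\|h_s\|
+(t-s)^{-1/4}\|h_s\|_\infty\Big)ds.
\]
The usual heat kernel estimates show that, for times up to $T$,
\begin{equation}\label{linshift}
\text{the shift changes }X(z)-X(z')\text{ by at most }C[h]\,|z-z'|^{1/2}.
\end{equation}

\begin{prop}\label{response}
Let $\|f\|\le R$, $\xi\in G$ and $\|h\|_1\le R$. The solution $u$ with noise
$\xi+h$ is defined on $[0,T]$. It is the unique continuous solution with norm
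at most $R_1$ of
\begin{equation}\label{AG}
u_t=\varphi_{0,t}(f)+\int_0^t\Phi_{s,t}(u_s)h_s\,ds,
\end{equation}
where $\varphi$ and $\Phi$ are computed from $\xi$. The following hold with
$C=C(R)$.
\begin{itemize}
\item[(a)] $|u(t,x)-f(x)-\int_0^t\sigma(u(s,x))h(s,x)ds|\le Ct^{1/16}$.
\item[(b)] $u$ is continuously differentiable in $h$ along finite dimensional
affine spaces of shifts. Its derivative $v$ in the direction $g$ satisfies
$\|v_t\|\le C\|g\|_1$ and
\begin{multline*}
\Big|v(t,x)-\sigma(u(t,x))\int_0^tg(s,x)ds\Big|\\
\le C\int_0^t\big((t-s)^{1/16}+[h](t-s)^{3/16}\big)\|g_s\|ds.
\end{multline*}
\item[(c)] For $z,z'\in[T/4,T]\times\T$, with $X$ computed from either $\xi$
or $\xi+h$,
\[
|u(z)-u(z')|\le C|X(z)-X(z')|+C(T^{-3/16}+[h])|z-z'|^{1/2}.
\]
\end{itemize}
\end{prop}

\noindent\textbf{Proof.} The counterterm does not depend on $h$. So the
approximate solution $u^\epsilon$ solves the approximate equation for $\xi$
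with the extra force $\sigma(u^\epsilon)h_\epsilon$. Differentiating
$s\mapsto\varphi^\epsilon_{s,t}(u_s^\epsilon)$ gives (\ref{AG}) for
$u^\epsilon,\varphi^\epsilon,h_\epsilon$, as long as
$\|u^\epsilon_s\|\le R_1$. This is the Alekseev--Gr\"obner formula. Gronwall's
lemma gives $1+\|u_t^\epsilon\|\le R_1$, so the formula holds on $[0,T]$.

The kernels $\Phi^\epsilon$ and $D\Phi^\epsilon$ are bounded and converge
uniformly, and $\|h_\epsilon-h\|_1\to0$. Gronwall's lemma therefore gives the
convergence of $u^\epsilon$, equation (\ref{AG}), and uniqueness. It also gives
differentiability, with
\begin{equation}\label{deriv}
v_t=\int_0^t\Phi_{s,t}(u_s)g_s\,ds+\int_0^tD\Phi_{s,t}(u_s)[v_s]h_s\,ds,
\qquad\|v_t\|\le C\int_0^t\|g_s\|ds.
\end{equation}
By (i) for the first derivative system,
\begin{equation}\label{nearid}
\|\Phi_{s,t}(u_s)\eta-\sigma(u_s)\eta\|_\infty\le C(t-s)^{1/16}\|\eta\|.
\end{equation}
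With (\ref{AG}) this proves (a).

Next, $\int_s^t\|h_r\|dr\le[h](t-s)^{3/16}$. By Fubini's theorem, the second
integral in (\ref{deriv}) is thus bounded by the right side of (b). In the
first integral use (\ref{nearid}) and the bound
$\|u_t-u_s\|_\infty\le C(t-s)^{1/16}+C\int_s^t\|h_r\|dr$, which follows from
(\ref{AG}) and (i). This proves (b).

For (c), let $w_t$ be $\varphi_{s,t}(f)$, or $\Phi_{s,t}(u_s)\eta$ with
$\|\eta\|\le1$. For $s\le t'\le t$,
\[
|w(z)-w(z')|\le C|X(z)-X(z')|+C|z-z'|^{1/2}(t-s)^{-3/16}.
\]
This follows from (iii) if $|z-z'|\le\frac12\sqrt{t-s}$, and from (i)
otherwise. It controls the first term of (\ref{AG}) and the integral over
$[0,t']$. By (\ref{nearid}), the integral over $[t',t]$ is at most
$C[h](t-t')^{1/4}$ in absolute value. Finally (\ref{linshift}) allows either
choice of $X$. \qed

\section{Absolute continuity results}\label{s3}

Fix $R$, $T$ and $f\in\mathcal C_M$ with $\|f\|\le R$. For $L\ge1$ we enlarge
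$G$ to
\[
G_L=\{\xi+h:\ \xi\in G,\ \|h\|_1\le R-1/L,\ [h]\le L\}.
\]
This is an analytic set, hence measurable, and Proposition \ref{response}
applies on it.

We also fix a \emph{chart} at a point $y_0\in M$. Choose linear maps
$\pi:\R^N\to\R^d$ and $\iota:\R^d\to\R^m$ with $\pi\sigma(y_0)\iota=I$. Let
$V_j$, $1\le j\le4$, be the open ball of radius $j\rho$ about $y_0$. Take
$\rho$ so small that $|\pi\sigma\iota-I|\le1/8$ on $V_4$ and $\pi$ is a
bi-Lipschitz diffeomorphism from $M\cap V_4$ onto an open set. Put $U=\pi u$.
From now on constants may depend on $R$, $T$, the chart and the number of
points considered, but not on $f$.

Consider points $z_i=(t_i,x_i)$ with $T/4\le t_1\le\dots\le t_K\le3T/4$, and
scales $\ell_i>0$. We call them \emph{admissible} if $|z_i-z_j|\ge\ell_i$ for
$j<i$, and the indices split into consecutive groups in such a way that
\begin{align*}
|t_i-t_j|&\le2K\ell_i^2&&\text{if $j$ is in the same group as $i$},\\
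t_i-t_j&\ge\ell_i^2&&\text{if $j$ is in an earlier group}.
\end{align*}
Take a smooth probability density $\chi$ supported in $(0,1)$, and a smooth
$\psi$ supported in $(-\frac14,\frac14)$ with $0\le\psi\le\psi(0)=1$. For a
number $\delta\le1/4$ chosen below and $a\in(\R^d)^K$, define
\[
e_i(s,x)=\frac{\sqrt{\ell_i}}{\delta\ell_i^2}\,
\chi\Big(\frac{t_i-s}{\delta\ell_i^2}\Big)\psi\Big(\frac{x-x_i}{\ell_i}\Big),
\qquad h_a=\sum_ie_i\,\iota a_i.
\]
With constants depending on $\delta$,
\begin{equation}\label{bumps}
\begin{gathered}
\|h_a\|_{L^2}+[h_a]\le C|a|,\qquad\|h_a\|_1\le C|a|\max_i\ell_i^{3/8},\\
|\xi(h_a)|\le C|a|\max_iO_{\ell_i}(z_i).
\end{gathered}
\end{equation}
The last bound comes from
$\xi(e_i)=-\int(X-X(z_i))(\partial_t+\partial_x^2)e_i$.

The following lemma is proved by changing variables along the shifts $h_a$, in
the spirit of the stratification method \cite{DLS}.

\begin{lemma}\label{density}
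One can choose $\delta$ so that, given $L,\Lambda\ge1$, there are
$\ell_0,c,C,L'$ with the following properties for all admissible points with
scales at most $\ell_0$.
\begin{itemize}
\item[(a)] Let $\phi,\phi^*\ge0$ be measurable on $\Omega\times\R^{Kd}$, with
$\phi(\xi+h_a,\by)\le\phi^*(\xi,\by)$ for $|a|\le1$. Then
\[
E\big[\phi(\xi,U(\bz));\,G_L,\,u(\bz)\in V_3^K\big]
\le C\prod_i\ell_i^{-d/2}\,\Big\|\int\phi^*(\xi,\by)d\by\Big\|_{L^2(P)}.
\]
\item[(b)] Suppose there is one group, all scales equal $\ell$, and $\phi\ge0$
is $\F_{t_1-\ell^2}$-measurable in $\xi$. Let
$\mathcal A=G_L\cap\{u(\bz)\in V_2^K,\ O_\ell(\bz)\le\Lambda\}$. Then
\begin{multline*}
E\big[\phi(\xi,U(\bz));\,G_{L'},\,u(\bz)\in V_3^K\big]\\
\ge c\,\ell^{-Kd/2}E\Big[\int_{|\by-U(\bz)|\le\Lambda\sqrt\ell}
\phi(\xi,\by)d\by;\ \mathcal A\Big].
\end{multline*}
\end{itemize}
\end{lemma}

\noindent\textbf{Proof.} First fix $\xi\in G_L$ with $u(\bz)\in V_p^K$, where
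$p$ is $2$ or $3$, and let $a_*\ge2$. Take $L'$ large and then $\ell_0$ small.
By (\ref{bumps}) and Proposition \ref{response}(b), for $|a|\le a_*$ we have
$\xi+h_a\in G_{L'}$, and the shifted value of $u(\bz)$ lies in $V_{p+1}^K$.

Let $F$ send $(\sqrt{\ell_i}\,a_i)_i$ to the shifted value of $U(\bz)$, and let
$F_{ji}$ be the $d\times d$ blocks of $DF$. By Proposition \ref{response}(b),
$F_{ji}=0$ when $j$ is in an earlier group than $i$. We may assume
$L'((2K+1)\ell_0^2)^{1/8}\le1$. Within a group, the same proposition then gives
\[
|F_{ji}-c_{ji}\,\pi\sigma(u(z_j))\iota|
\le C_1\Big(\frac{t_j-t_i}{\ell_i^2}+\delta\Big)_+^{1/16},\qquad
c_{ji}=\ell_i^{-1/2}\int_0^{t_j}e_i(s,x_j)ds,
\]
with $C_1$ independent of $\delta,L,a_*$. Here $0\le c_{ji}\le1$ and
$c_{ii}=1$. If $j<i$ then $c_{ji}=0$, because either $t_i-t_j\ge\ell_i^2/4$ or
$|x_i-x_j|\ge\ell_i/2$. Thus, within a group,
\[
|F_{ii}-I|\le\tfrac18+C_1\delta^{1/16},\quad
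|F_{ji}|\le C_1\delta^{1/16}\ \ (j<i),\quad|F_{ji}|\le C_2\ \ (j>i),
\]
with $C_2$ also independent of $\delta,L,a_*$. Choose $\theta\le1$ with
$KC_2\theta\le1/8$, and then $\delta$ with
$KC_1\theta^{-K}\delta^{1/16}\le1/8$. In the norm $\max_j\theta^j|y_j|$, the
part of $DF$ belonging to each group is within $1/2$ of the identity. Treating
the groups in order, we see that $F$ is injective and that
$2^{-Kd}\le|\det DF|\le2^{Kd}$. In the setting of (b), with
$a_*=2\theta^{-K}\Lambda$, the contraction principle shows also that the image
of $F$ contains the ball of radius $\Lambda\sqrt\ell$ about $F(0)$.

Now use the Cameron--Martin formula
\[
E[\Psi(\xi)]=E\big[\Psi(\xi+h_a)
\exp(-\xi(h_a)-\tfrac12\|h_a\|_{L^2}^2)\big].
\]
For (a), average it over $|a|\le1$. If the integrand is nonzero for some $a_0$,
the preceding argument applies to $\xi+h_{a_0}$ with $a_*=2$, and we change
variables by $F$. By (\ref{bumps}) and Lemma \ref{osc}, the supremum over $a$
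of the exponential is bounded in $L^2(P)$. The Cauchy--Schwarz inequality
finishes the proof of (a).

For (b), average over $|a|\le a_*$ and keep only $\xi\in\mathcal A$. There the
exponential is bounded below, by (\ref{bumps}). The shift does not affect
$\phi(\xi,\cdot)$, and the same change of variables gives the result. \qed

\medskip

To separate visits at different times we use the strong Feller property. The
proof adapts the compensating shift of Hairer and Mattingly \cite{HM} to $M$.

\begin{lemma}\label{feller}
For each $s>0$ there is a probability measure $m_s$ on $\mathcal C_M$ such
that, for every $f\in\mathcal C_M$, the law of $u_s$ on $\{s<\zeta\}$ is
absolutely continuous with respect to $m_s$.
\end{lemma}

\noindent\textbf{Proof.} It is enough to show that this law is continuous in
$f$ in total variation. Then we take for $m_s$ a mixture over a countable dense
set of initial conditions, normalised (or any $m_s$, if all these laws vanish).

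Let $R=\|f\|+1$ and $T\le s\wedge1$. For $f'$ close to $f$, project the segment
between them onto $M$. This gives a $C^1$ path $(f_t)_{t\le T}$ in
$\mathcal C_M$ from $f$ to $f'$, with $\|\dot f_t\|\le C(f,T)\|f-f'\|$. For
$t\le T$ and $\xi\in G(R,t)$ put
\[
w_t=\varphi_{0,t}(f_t),\qquad h_t=\sigma(w_t)^+D\varphi_{0,t}(f_t)\dot f_t,
\]
where $\sigma^+$ is the pseudo-inverse, which is smooth on $M$. Otherwise put
$h_t=0$. Then $h$ is adapted and $\|h_t\|\le C(f,T)\|f-f'\|$.

By (H) and continuity of the flow, $D\varphi_{0,t}(f_t)\dot f_t$ is almost
surely tangent to $M$ along $w_t$, so it equals $\sigma(w_t)h_t$. Write
\[
w_t=\varphi_{0,t}(f)+\int_0^tD\varphi_{0,t}(f_r)\dot f_r\,dr
\]
and use $D\varphi_{0,t}(f_r)=D\varphi_{r,t}(w_r)D\varphi_{0,r}(f_r)$. We find
that $w$ solves (\ref{AG}) on $G(R,T)$. On this event the solution from $f$
with noise $\xi+h$ therefore agrees at time $T$ with the solution from $f'$
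with noise $\xi$. By Girsanov's theorem, the law of $\xi+h$ tends to that of
$\xi$ in total variation as $f'\to f$. By the Markov property, the distance
between the two laws at time $s$ has upper limit at most $1-P(G(R,T))$. Let
$T\to0$. \qed

\section{Hitting sets}\label{s4}

A \emph{type} is a list $\bk=(k_1,\dots,k_q)$ of positive integers. We say that
$y\in M$ is a point of type $\bk$ over $D\subseteq(0,\infty)\times\T$ if there
are times $t_1<\dots<t_q<\zeta$ such that, for each $j$, we have $u(t_j,x)=y$
for at least $k_j$ values of $x$ with $(t_j,x)\in D$. Put
\[
\beta(k)=k(d-2)-4,\qquad
\kappa_\beta(r)=\begin{cases}r^{-\beta},&\beta>0,\\
\log(2+1/r),&\beta=0,\\1,&\beta<0,\end{cases}
\qquad\kappa_\bk=\prod_{j=1}^q\kappa_{\beta(k_j)}.
\]
Let $I_\bk(\mu)=\iint\kappa_\bk(|y-y'|)\mu(dy)\mu(dy')$. The capacity
$\Cp_\bk(A)$ is the supremum of $1/I_\bk(\mu)$ over probability measures $\mu$
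on $A$.

\begin{theorem}\label{hitting}
Assume (H). Let $A\subseteq M$ be compact, and let
$D\subseteq(0,\infty)\times\T$ be an open set which meets $\{t<\zeta\}$ with
positive probability. Then
\[
P(A\text{ contains a point of type $\bk$ over }D)>0
\quad\Longleftrightarrow\quad\Cp_\bk(A)>0.
\]
\end{theorem}

The points of type $(1)$ form the range, and $\beta(1)=d-6$. Types $(2)$ and
$(1,1)$ are the two kinds of double point in \cite{MT}. We prepare one lemma
for each direction. Write $K=k_1+\dots+k_q$.

\begin{lemma}\label{lower}
Given $L,\Lambda\ge1$, there are $\ell_0,c>0$ with the following property. Let
$\ell\le\ell_0$ and $z_0=(t_0,x_0)$ with $t_0\in[T/3,2T/3]$. Let the event $H$
and the vector $Y\in\R^d$ be $\F_{t_0}$-measurable, and let $\mu$ be a
probability measure on the closed unit ball of $\R^d$. Put
\[
\mathcal E=H\cap G_L\cap\{u(z_0)\in V_1,\ |U(z_0)-Y|\le\sqrt\ell,\
O_{6K\ell}(z_0)\le\Lambda\}.
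\]
Then with probability at least $cP(\mathcal E)^2/I_\bk(\mu)$, the event $H$
occurs and there is a point $y\in V_4$ of type $\bk$ over
\[
[t_0,t_0+(2q+1)\ell^2]\times[x_0,x_0+(2K+1)\ell]
\]
with $\pi y\in Y+\sqrt\ell\,\mathrm{supp}\,\mu$. If $q=1$ we may also require
$t_1=t_0+3\ell^2$, provided $\kappa_\bk$ is replaced by $\kappa_{d-2}^K$.
\end{lemma}

\noindent\textbf{Proof.} Let the $j$th time range over
$t_0+\ell^2[2j,2j+1]$. At that time take $k_j$ positions, the $p$th ranging
over $x_0+\ell[2p,2p+1]$. This gives a compact family of $K$-tuples $\bz$, on
which $d\bz$ denotes the uniform probability measure. Let $\omega_\eta$ be the
uniform density on the ball of radius $\eta\le1$ in $\R^d$. Define
\begin{align*}
\phi_\eta(\by)&=\mathbf 1_H\int\prod_{i=1}^K
\omega_\eta\Big(\frac{y_i-Y}{\sqrt\ell}-v\Big)\mu(dv),\\
N_\eta&=\mathbf 1_{G_{L'}}\int\mathbf 1(u(\bz)\in V_3^K)\,
\phi_\eta(U(\bz))\,d\bz.
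\end{align*}
On $\mathcal E$ we have $O_\ell(\bz)\le C$, and Proposition \ref{response}(c)
gives $|U(z_i)-Y|\le C\sqrt\ell$ and $u(z_i)\in V_2$. Since
$\int\phi_\eta=\mathbf 1_H\ell^{Kd/2}$, Lemma \ref{density}(b) provides $L'$
such that
\begin{equation}\label{first}
E[N_\eta]\ge cP(\mathcal E).
\end{equation}

For the second moment take two tuples $\bz,\bz'$. Their $2K$ points form $q$
groups, one for each time interval. In each group, give the scale $\ell$ to the
$k_j$ points with the earlier time. Give their partners the scales
$\ell_i=\ell\wedge|z_i-z_i'|$, and note that $|z_i-z_i'|\le2\ell_i$. These
points are admissible. By Proposition \ref{response}(c), the function
\[
\prod_{i=1}^K\Big(\frac{\sqrt{\ell_i}+|X(z_i)-X(z_i')|}
{\sqrt{\ell_i}+|y_i-y_i'|}\Big)^{d+1}
\]
is bounded below on $G_{L'}$ when $(\by,\by')=(U(\bz),U(\bz'))$. Apply Lemma
\ref{density}(a) to its product $\phi$ with $\phi_\eta(\by)\phi_\eta(\by')$. By
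(\ref{linshift}) we may take $\phi^*=C\phi$. With $\rho_i=\sqrt{\ell_i/\ell}$
and $\gamma_i(v)=\rho_i(\rho_i+|v|)^{-d-1}$, we obtain
\[
E[N_\eta^2]\le C\iint\!\!\iint\prod_i(\omega_\eta*\omega_\eta*\gamma_i)(v-v')
\,\mu(dv)\mu(dv')\,d\bz\,d\bz'.
\]
Put $r=|v-v'|$. The $i$th factor is at most $C(\rho_i+r)^{-d}$. This is clear
if $r\ge4\eta$. Otherwise use the bound $C\min(\eta^{-d},\rho_i^{-d})$, which
holds because $\int\gamma_i\le C$. Integration over the parameters of the $j$th
group now gives at most
\begin{align*}
C\int_0^1\Big(\int_0^1(t^{1/4}+x^{1/2}+r)^{-d}dx\Big)^{k_j}dt
&\le C\int_0^1\kappa_{d-2}(t^{1/4}+r)^{k_j}dt\\
&\le C\kappa_{\beta(k_j)}(r).
\end{align*}
Hence $E[N_\eta^2]\le CI_\bk(\mu)$. By (\ref{first}) and the Cauchy--Schwarz
inequality, $P(N_\eta>0)\ge cP(\mathcal E)^2/I_\bk(\mu)$. With at least this
probability $N_{1/n}>0$ for infinitely many $n$. Compactness, continuity and
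the injectivity of $\pi$ on $M\cap V_4$ then produce the required point. For
the last assertion, fix the time and omit the integral over $t$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{hitting} when $\Cp_\bk(A)>0$.}
Choose $(s,x_0)\in D$ with $P(s<\zeta)>0$. By the Markov property at $s$, it is
enough to treat an arbitrary $f\in\mathcal C_M$, with $D$ replaced by a
neighbourhood of $(0,x_0)$. Take a measure of finite energy on $A$, and a chart
at a point $y_0$ of its support. We first steer the string to $y_0$.

As $M$ is connected, there is a smooth family of paths $w^v:[0,1]\to M$,
indexed by $v$ in a small closed ball $B$ about $0\in\R^d$, with
\[
w^v(0)=f(x_0),\qquad w^v(1)\in V_1,\qquad\pi w^v(1)=\pi y_0+v.
\]
Put $\eta^v=\sigma(w^v)^+\dot w^v$ and fix $R\ge\|f\|$ with
$\int_0^1|\eta^v|\le R-1$ for all $v$. Let $t_0=T/2$, $z_0=(t_0,x_0)$, and
$h^v(t,x)=t_0^{-1}\eta^v(t/t_0)\mathbf 1(t\le t_0)$. For $\xi\in G$,
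Proposition \ref{response}(a) and Gronwall's lemma show that the solution $u^v$
with noise $\xi+h^v$ satisfies
\[
|u^v(z_0)-w^v(1)|\le CT^{1/16},
\]
with $C$ independent of $T$. Fix $T$ small, so that in particular
$P(G)\ge3/4$. Then $u^v(z_0)\in V_1$, and the continuous map
$v\mapsto v+\pi y_0-\pi u^v(z_0)$ sends $B$ into itself. By Brouwer's theorem,
$\pi u^v(z_0)=\pi y_0$ for some $v$.

Choose $\Lambda_0$ with $P(O_{6K\ell}(z_0)\le\Lambda_0)\ge3/4$ for all small
$\ell$. In Lemma \ref{lower} take $H=\Omega$, $Y=\pi y_0$,
$L=1+\sup_v[h^v]$ and $\Lambda=\Lambda_0+CL$, and fix a small $\ell$. By
continuity in $v$ and (\ref{linshift}), with probability at least $1/2$ there
is a rational $v$ with $\xi+h^v\in\mathcal E$. So one fixed $v$ works with
positive probability, and $P(\mathcal E)>0$ by the Cameron--Martin theorem.
Finally, restrict our measure on $A$ to a small neighbourhood of $y_0$,
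normalise it, and let $\mu$ be its image under
$y\mapsto\pi(y-y_0)/\sqrt\ell$. This has finite energy, and Lemma \ref{lower}
applies. \qed

\medskip

For the converse, fix disjoint closed arcs $J_1,\dots,J_k$. On $G$, let
$\mathcal R$ be the set of all $\pi y$, $y\in\bar V_1$, such that
$u(t,x_1)=\dots=u(t,x_k)=y$ for some $t\in[T/3,2T/3]$ and $x_i\in J_i$. Off $G$
let $\mathcal R$ be empty.

\begin{lemma}\label{upper}
There is $C$, depending also on the arcs, such that for every compact
$A\subseteq\R^d$,
\[
P(\mathcal R\cap A\ne\emptyset)\le C\,\Cp_{(k)}(A).
\]
\end{lemma}

\noindent\textbf{Proof.} Write $\beta=\beta(k)=kd-(2k+4)$. The case $\beta<0$
is trivial, so let $\beta\ge0$. We may assume
$\emptyset\ne A\subseteq\pi\bar V_1$. Let
$\hat A=\{(y,\dots,y):y\in A\}\subseteq\R^{kd}$. We shall choose a large
$\Lambda$ and then a large $n_0$, both independent of $A$.

\smallskip\noindent\emph{Step 1: a measure with large potential.}
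We use the dyadic form of the energy, as in \cite{PP}. Let $\mathcal D_n$ be
the half-open dyadic cubes of side $2^{-n}$ in $\R^{kd}$, and let $B_n(\by)$ be
the one containing $\by$. For $n_1\ge n_0$, minimise
\[
\sum_{n=n_0}^{n_1}2^{n\beta}\sum_{B\in\mathcal D_n}\mu(B)^2
\]
over probability measures on $\hat A$. This is a finite dimensional problem.
Let $\mu$ be a minimiser and $e$ the minimum. Varying $\mu$ towards a point
mass gives $\sum_n2^{n\beta}\mu(B_n(\by))\ge e$ for every $\by\in\hat A$. Also
\[
(\mu\otimes\mu)(|\by-\by'|\le2^{-n})\le3^{kd}\sum_{B\in\mathcal D_n}\mu(B)^2,
\]
so $e\ge c\iint\kappa_\beta(|\by-\by'|\vee2^{-n_1})\,d\mu\,d\mu$. By weak
compactness, $\limsup_{n_1\to\infty}1/e\le C\,\Cp_{(k)}(A)$.

Obtain $\nu$ from $8\mu/e$ by spreading its mass uniformly within each cube of
$\mathcal D_{n_1}$. Then $\nu$ has a density $\phi_0$ and total mass
$|\nu|=8/e$. For $n_0\le n\le n_1$ put $w_n(\by)=2^{n\beta}\nu(B_n(\by))$, so
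that
\begin{equation}\label{potential}
\sum_nw_n(\by)\ge8\qquad\text{for all }\by\in\hat A.
\end{equation}
It suffices to prove $P(\mathcal R\cap A\ne\emptyset)\le C|\nu|$, with $C$
independent of $n_1$.

We identify $(t,x_1,\dots,x_k)$ with the tuple $\bz=((t,x_i))_i$. Let
$\mathbf Z=(\tau,x_1^*,\dots,x_k^*)$ be the lexicographically first point of
$\mathcal Z=[T/3,2T/3]\times\prod J_i$ at which $t<\zeta$,
$u(\bz)\in\bar V_1^k$ and $U(\bz)\in\hat A$. Let $\mathcal H$ be the event that
$G$ occurs and $\mathbf Z$ exists, and put $\mathbf Y=U(\mathbf Z)$. Call $n$
\emph{good} if $O_{4^{1-n}}(\mathbf Z)\le\Lambda$, and \emph{bad} otherwise.
Set
\[
W=\sum_{n\text{ good}}w_n(\mathbf Y).
\]

\smallskip\noindent\emph{Step 2: $P(\mathcal H,\,W<1)\le C|\nu|$.}
Sort the levels by weight:
\[
S_0(\by)=\{n:w_n(\by)>1\},\qquad
S_j(\by)=\{n:2^{-j}<w_n(\by)\le2^{1-j}\}\quad(j\ge1).
\]
Suppose $W<1$. We claim that some $S_j(\mathbf Y)$ has more than $j$ elements,
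at least half of them bad. If $S_0(\mathbf Y)$ is nonempty it serves, since all
its elements are bad. Suppose it is empty and the claim fails. The classes with
at most $j$ elements contribute at most $\sum_jj2^{1-j}=4$ to
$\sum_nw_n(\mathbf Y)$. The others contribute at most $4W<4$. This contradicts
(\ref{potential}).

For $l>j\ge0$, let $\mathcal B_{j,l}$ consist of the cubes
$B\in\mathcal D_n$, of any level $n$, such that $n$ is the $l$th smallest
element of $S_j(\by)$ for $\by\in B$. This condition, and the set $S(B)$ of the
first $l$ elements, depend only on $B$. The cubes of $\mathcal B_{j,l}$ are
disjoint, and each satisfies $2^{-n\beta}\le2^j\nu(B)$. We show that
\begin{equation}\label{bad}
P(\mathcal H,\ \mathbf Y\in B,\text{ at least half of $S(B)$ is bad})
\le C2^{-n\beta}4^{-l}.
\end{equation}
Summing over $B$, $l$ and $j$ then gives
$C|\nu|\sum_{l>j\ge0}2^j4^{-l}\le C|\nu|$, as required.

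Take $C2^{n(2k+4)}$ tuples $\bz\in\mathcal Z$ such that every tuple in
$\mathcal Z$ is within $4^{-n}$ of one of them, point by point. On the event in
(\ref{bad}), such a tuple near $\mathbf Z$ satisfies $u(\bz)\in V_2^k$ by (i),
if $n_0$ is large. By Proposition \ref{response}(c) and the definition of a bad
level, it also satisfies
\[
\mathrm{dist}(U(\bz),B)\le C2^{-n}(1+O_{4^{-n}}(\bz)),\qquad
\sum_{n'\in S(B)}O_{4^{2-n'}}(\bz)\ge\Lambda l/4.
\]
Apply Lemma \ref{density}(a) to the indicator of these two conditions, with
$L=1$ and one fixed scale smaller than the gaps between the arcs. The shifts
change each oscillation by at most a constant $C_3$, by (\ref{linshift}). So
the probability for a given $\bz$ is at most
\[
C2^{-nkd}\,\big\|(1+O_{4^{-n}}(\bz))^{kd}\big\|_{L^4}\,
P\Big(\sum_{n'\in S(B)}O_{4^{2-n'}}(\bz)\ge(\Lambda/4-C_3)l\Big)^{1/4}.
\]
By Lemma \ref{osc} we can fix $\Lambda$, independently of $n_0$, so that this
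is at most $C2^{-nkd}4^{-l}$. Summing over $\bz$ proves (\ref{bad}).

\smallskip\noindent\emph{Step 3: $E[W;\mathcal H]\le C|\nu|$.}
For a deterministic $\bz=(t,x_1,\dots,x_k)$ and $\ell=4^{-n}$, let $H_n(\bz)$
be the event that $\mathbf Z$ exists and
\[
\ell^2\le t-\tau<2\ell^2,\qquad|x_i-x_i^*|\le\ell\quad\text{for all }i.
\]
Since $\mathbf Z$ is a first hit, $H_n(\bz)\in\F_{t-\ell^2}$. For fixed $\bz$
these events are disjoint in $n$. For large $n_0$ they are empty unless $\bz$
lies in a small fixed neighbourhood $\mathcal Z'$ of $\mathcal Z$.

Suppose that $\mathcal H$ and $H_n(\bz)$ occur and $n$ is good. Then
$O_\ell(\bz)\le2\Lambda$ and $u(\bz)\in V_2^k$. By Proposition
\ref{response}(c), the cube $B_n(\mathbf Y)$ lies within $C\Lambda\sqrt\ell$ of
$U(\bz)$. For large $n_0$, Lemma \ref{density}(b) applied to
$\mathbf 1_{H_n(\bz)}\phi_0$ therefore gives
\begin{multline*}
E[\phi_0(U(\bz));\,H_n(\bz),\,G_{L'},\,u(\bz)\in V_3^k]\\
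\ge c\,2^{nkd}E[\nu(B_n(\mathbf Y));\,H_n(\bz),\,\mathcal H,\,n\text{ good}].
\end{multline*}
Given $\mathbf Z$, the set of $\bz$ for which $H_n(\bz)$ occurs has Lebesgue
measure $2^k2^{-n(2k+4)}$. Integrating over $\bz$ and summing over $n$, we get
\[
c\,E[W;\mathcal H]\le\int_{\mathcal Z'}
E[\phi_0(U(\bz));\,G_{L'},\,u(\bz)\in V_3^k]\,d\bz\le C|\nu|.
\]
The last inequality is Lemma \ref{density}(a) at a fixed scale.

Steps 2 and 3 give $P(\mathcal H)\le C|\nu|$. \qed

\medskip

It remains to combine several times. Products of kernels are familiar from
intersections of independent Markov processes \cite{FS,Pe}. Here we obtain them
from two facts of potential theory. For a nonnegative, lower semicontinuous,
symmetric convolution kernel $\mathsf B$, let $\mathsf c(A)$ be the infimum of
$\|F\|_2^2$ over $F\ge0$ with $\mathsf B*F\ge1$ on $A$. First, for compact $A$,
the number $\mathsf c(A)$ is the reciprocal of the least energy, for the kernel
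$\mathsf B*\mathsf B$, of a probability measure on $A$
\cite[Theorem 2.5.1]{AH}. Second, if $\mathsf B$ is a Bessel kernel, then
$\mathsf c$ is inner regular on open sets, and by \cite[Theorem 7.1.1]{AH}
\begin{equation}\label{strong}
\int_0^\infty\mathsf c(\{\mathsf B*F>\lambda\})\,\lambda\,d\lambda
\le C\|F\|_2^2.
\end{equation}

\medskip

\noindent\textbf{Proof of Theorem \ref{hitting} when $\Cp_\bk(A)=0$.}
We make two reductions. The times $t_j$ of a point of type $\bk$ lie inside
rational intervals $[s_j,s_j']$ with
$0=s_0'<s_1<s_1'<\dots<s_q'<\zeta$. By Lemma \ref{feller} and the Markov
property, the joint law of the restrictions of $u$ to these intervals, on
$\{s_q'<\zeta\}$, is absolutely continuous with respect to that of independent
strings with initial laws $m_{s_j-s_{j-1}'}$. So it suffices to show that, for
$q$ independent strings, almost surely no point of $A$ has type $(k_j)$ for the
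$j$th string for every $j$.

Next we may assume $A\subseteq\bar V_1$ for one chart. By Proposition
\ref{local}, every time $0<t<\zeta$ belongs to an interval $s+[T/3,2T/3]$ with
$s,T$ rational and $R$ an integer such that $\|u_s\|\le R$ and
$\xi(s+\cdot)\in G(R,T)$. So the projections of the points of type $(k_j)$ in
$\bar V_1$ are covered by countably many sets $\mathcal R$, formed from the
string restarted at such times $s$ and taken to be empty unless $s<\zeta$ and
$\|u_s\|\le R$. Lemma \ref{upper} applies to each of them, by the Markov
property. We must therefore show that
\begin{equation}\label{goal}
P(\mathcal R_1\cap\dots\cap\mathcal R_q\cap\pi A\ne\emptyset)=0
\end{equation}
for independent random compact sets $\mathcal R_j\subseteq\pi\bar V_1$
satisfying the bound of Lemma \ref{upper} with $k=k_j$.

If some $\beta(k_j)\ge d$, then every compact set in $\R^d$ has zero
$\Cp_{(k_j)}$, so $\mathcal R_j$ is almost surely empty. Otherwise let
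$\mathsf B_j$ be the Bessel kernel on $\R^d$ of order $(d-\beta(k_j))/2$. On
bounded sets $\mathsf B_j*\mathsf B_j$ is comparable to $\kappa_{\beta(k_j)}$.
Apply Lemma \ref{upper} to compact subsets of the open sets
$\{\mathsf B_j*F>\lambda\}$ and use (\ref{strong}). This gives
\[
E\Big[\sup_{\mathcal R_j}(\mathsf B_j*F)^2\Big]\le C\|F\|_2^2
\qquad(F\ge0).
\]
The kernels are positive, so a supremum over the other variables can be moved
inside the convolution in the $j$th variable. Using independence and treating
one variable at a time, we get, for
$\mathsf B=\mathsf B_1\otimes\dots\otimes\mathsf B_q$ and $F\ge0$ on $\R^{qd}$,
\[
E\Big[\sup_{\mathcal R_1\times\dots\times\mathcal R_q}(\mathsf B*F)^2\Big]
\le C\|F\|_2^2.
\]
On the compact set $\{(y,\dots,y):y\in\pi A\}$ the kernel
$\mathsf B*\mathsf B$ is comparable to $\kappa_\bk$. Since $\Cp_\bk(A)=0$,
there are $F\ge0$ of arbitrarily small norm with $\mathsf B*F\ge1$ on this set.
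This proves (\ref{goal}). \qed

\section{Multiple points}\label{s5}

We now determine which types occur at all, and we also treat a fixed time.

\begin{theorem}\label{multiple}
Assume (H). Fix a type $\bk$, an integer $k\ge2$ and a time $t_*>0$. Each of
the following holds with probability one.
\begin{itemize}
\item[(a)] If $\sum_j\beta(k_j)^+<d$, there are points of type $\bk$ over every
open set that meets $\{t<\zeta\}$.
\item[(b)] If $\sum_j\beta(k_j)^+\ge d$, there are no points of type $\bk$.
\item[(c)] If $k(d-2)<d$ and $t_*<\zeta$, then on every nondegenerate arc
$u(t_*,\cdot)$ takes some value at least $k$ times.
\item[(d)] If $k(d-2)\ge d$ and $t_*<\zeta$, then $u(t_*,\cdot)$ takes each
value fewer than $k$ times.
\end{itemize}
\end{theorem}

\noindent\textbf{Remarks}

\noindent{\bf 1.} Part (b) is immediate from Theorem \ref{hitting}. Indeed
$\kappa_\bk(r)\ge cr^{-d}$ for $r\le1$, so all compact subsets of $M$ have zero
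capacity.

\noindent{\bf 2.} Type $(k)$ occurs exactly when $(k-1)d<2k+4$. Since
$\beta(k)\ge k\beta(1)$, the easiest type with $k$ visits in total is
$(1,\dots,1)$, and it occurs exactly when $(k-1)d<6k$. This completes the list
in the introduction. As an example of a mixed type, points of type $(2,1)$
exist if and only if $d\le6$.

\medskip

\noindent\textbf{Proof of Theorem \ref{multiple} (a) and (c): existence.}
Fix $z_*=(t_*,x_*)$ and $\eta>0$. Let $\mathcal N\in\F_{t_*}$ be the event that
$t_*<\zeta$ and no multiple point of the required kind arises from
$\{|z-z_*|\le\eta,\ t\le t_*\}$. By taking countably many $z_*$ and $\eta$, it
suffices to show $P(\mathcal N)=0$. By Proposition \ref{local} and the Markov
property at $t_*-T/2$, we may suppose that $t_*=T/2$ and $\|f\|\le R$. It is
then enough to show, for each chart, that
\[
p=P(\mathcal N\cap G\cap\{u(z_*)\in V_1\})=0.
\]
Suppose $p>0$. In Lemma \ref{lower} take $L=1$ and
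\[
z_0=(t_*-(2q+1)\ell^2,x_*),\qquad Y=U(z_0),\qquad
H=\{P(\mathcal N\mid\F_{t_0})>1/2\}.
\]
Let $\mu$ be uniform on the unit ball, which has finite energy by hypothesis.
For (c) use the last assertion of the lemma, with type $(k)$.

The filtration is left continuous, so $P(H\triangle\mathcal N)\to0$ as
$\ell\to0$. For large $\Lambda$, Lemma \ref{osc} then gives
$\liminf_{\ell\to0}P(\mathcal E)\ge p/2$. Lemma \ref{lower} yields
$P(H\setminus\mathcal N)\ge cp^2$ for all small $\ell$, a contradiction. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{multiple} (d): non-existence at a fixed
time.} As above we may suppose $t_*=T/2$, work on $G$, and consider values in
$V_1$ taken on $k$ disjoint closed arcs. Cover the product of the arcs by
$C\ell^{-k}$ boxes $\prod_i[x_i,x_i+\ell]$. For one box put $z_i=(t_*,x_i)$ and
\[
W_i(v)=\ell^{-1/2}(X(t_*,x_i+\ell v)-X(z_i)),\qquad0\le v\le1.
\]
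Define $\Sigma(\pi y)=\pi\sigma(y)$ for $y\in M\cap V_4$. Consider the compact
set
\[
Q(W,y_1)=\Big\{\big(\Sigma(y_1)(W_i(v_i)-W_1(v_1))\big)_{i=2}^k:\
v\in[0,1]^k\Big\}\subseteq\R^{(k-1)d}.
\]
Suppose the box produces a $k$-fold point in $V_1$. By (i), $u(\bz)\in V_2^k$
and $|u(z_i)-u(z_1)|\le C\ell^{1/8}$. By (iii), the vector
$\ell^{-1/2}(U(z_1)-U(z_i))_{i=2}^k$ then lies within
$C\ell^{1/8}(1+\|W\|_\infty)$ of $Q(W,U(z_1))$.

Apply Lemma \ref{density}(a) at a fixed scale. The shifts are smooth, and
change $W$ by $O(\sqrt\ell)$, which is absorbed by increasing $C$. So the
probability for this box is at most $C\ell^{(k-1)d/2}\|\Psi_\ell\|_{L^2}$,
where
\[
\Psi_\ell=\int_{\pi(M\cap V_2)}\mathrm{Leb}\big\{\by:\
\mathrm{dist}(\by,Q(W,y_1))\le C\ell^{1/8}(1+\|W\|_\infty)\big\}\,dy_1.
\]
Since $(k-1)d/2\ge k$, it remains to show that $\|\Psi_\ell\|_{L^2}\to0$,
uniformly over the boxes.

The Fourier series of $X(t_*,\cdot)$ shows that, on a larger probability space,
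it differs from a multiple of a Brownian bridge by a smooth Gaussian function.
Hence $\|W-B\|_\infty=O(\sqrt\ell)$ in every $L^p$, where $B_1,\dots,B_k$ are
independent Brownian motions of fixed variance. The matrix $\Sigma(y_1)$ has
rank $d$. When $k(d-2)\ge d$, the paths of $k$ independent Brownian motions in
$\R^d$ with distinct starting points almost surely have no common point. This
is the theorem of Dvoretzky, Erd\H{o}s, Kakutani and Taylor; see
\cite[Section 9.1]{MP}. By Fubini's theorem the compact set $Q(B,y_1)$ is
almost surely Lebesgue null, so the volumes of its neighbourhoods decrease to
zero. It follows that $\Psi_\ell\to0$ in probability, uniformly over the boxes.
As $\Psi_\ell$ is bounded in $L^4$, the convergence holds in $L^2$. \qed

\end{document}
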